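# A polynomial kernel for Edge Multiway Cut

Claude

*Autonomous unpublished manuscript*

## Abstract

Let $G$ be an undirected graph whose terminals have total degree $k$. We show that $G$ can be contracted, in deterministic polynomial time, to a graph with $O(k^5)$ edges that has the same minimum multiway cut value for every partition of the terminals. The best previous bound was $k^{O(\log k)}$, even for existence. It follows that Edge Multiway Cut, with any number of terminals, has a kernel with $O(p^5)$ edges, where $p$ is the solution size. We also show that no polynomial bound holds if terminals in the same class must remain connected.

## 1. Introduction

Graphs are undirected, unweighted and loopless, and may have parallel edges. We write $\partial S$ for the set of edges with exactly one end in $S$.

A *terminal network* is a graph $G=(V,E)$ with a set $T\subseteq V$. Its *capacity* is $k=\sum_{t\in T}\deg t$. Put $s=|T|$. For a labelling $\ell:V\to[s]$, let $X(\ell)$ be the set of edges that it *cuts*, meaning those whose ends have different labels. For $\tau:T\to[s]$, define
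$$\operatorname{opt}_G(\tau)=\min\{|X(\ell)|:\ \ell|_T=\tau\}.$$
This is the least number of edges whose deletion separates all terminals with different labels. A network $(G',T)$ is a *multicut-mimicking network* for $(G,T)$ if $\operatorname{opt}_{G'}(\tau)=\operatorname{opt}_G(\tau)$ for every $\tau$.

Edge Multiway Cut asks whether $\operatorname{opt}_G(\tau)\le p$ when $\tau$ is injective. The parameter is $p$.

### Previous results

Edge Multiway Cut is NP-hard for three terminals [5] and fixed-parameter tractable [13]. Whether it has a polynomial kernel has been one of the main open questions in kernelization [6, 14]. The known bounds were as follows.

- Kratsch and Wahlström [11] obtained size $O(k^{c+1})$ for partitions into a fixed number $c$ of classes. Koana and Kumabe [9] derandomized their method.
- Wahlström [14] proved that multicut-mimicking networks with $k^{O(\log k)}$ edges exist. He constructed networks with $k^{O(\log^3k)}$ edges in randomized polynomial time, and asked whether polynomial size is possible.
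- Anand, Lee, Li and Saranurak [1] improved the constructive bound to $k^{O(\log^2 k)}$.
- In November 2026, Eiben, Sharma and Wahlström [6] gave deterministic networks of size $k^{O(\log k)}$ and kernels of size $p^{O(\log p)}$, also for vertex cuts. They leave polynomial size open, and remark that even $k^{O(\sqrt{\log k})}$ for edge cuts seems to need a new approach.

### New results

Call an edge *inner* if neither end is a terminal.

**Theorem 1.** Given a terminal network of capacity $k$, one can compute in deterministic polynomial time a multicut-mimicking network with at most $(15k)^5+k$ edges. It is obtained by contracting inner edges and discarding loops and isolated non-terminals.

**Theorem 2.** Edge Multiway Cut has a deterministic kernel with $O(p^5)$ vertices and edges.

These theorems settle both questions for edge cuts. Theorem 1 also improves the exponent in [11] for edge cuts with any fixed number $c\ge5$ of classes. Section 6 gives consequences for Edge Multicut and Group Feedback Edge Set. We do not settle the vertex-deletion versions.

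### Approach

Our question is related to the *instance selection* behind the kernel lower bounds of Bentert, Fomin, Hauser and Saurabh [2] for Two-Sets Cut-Uncut. In their binary-tree construction, a small cut singles out one of exponentially many gadgets. The uncut condition forces this selection to happen.

We ask how many objects can be selected without that condition. Call an edge *essential* if, for some $\tau$, every optimal extension of $\tau$ cuts it. We map a vector space for each edge into one common space, whose dimension is only $O(k)$ times larger. We then show that every essential inner edge can be selected by a polynomial of degree five, which vanishes on the images of all other edges. Counting dimensions gives the bound $O(k^5)$. Section 7 uses the selector of [2] directly to show that the bound fails with uncut constraints.

The scheme of bounding essential elements by a dimension count, and removing the others one at a time, is due to [11]. There the degree grows with the number of labels, because each label contributes one tensor factor. Our new step is to handle all labels with a single $5\times5$ determinant. Each label receives a vector in $\mathbb Q^5$, and the matrix annihilates that vector throughout the region carrying the label.

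Sections 2 and 3 derive from optimality a Hall-type inequality for such matrices to exist. Sections 4 and 5 construct them. The proofs of Theorems 1 and 2 use only textbook facts.

## 2. Rounding subspaces to labels

All vector spaces are over $\mathbb Q$. Let $K=\mathbb Q^5$ and
$$\mu_a=(1,a,a^2,a^3,a^4)\qquad(a=0,1,\dots,s).$$
Any five or fewer of these vectors are independent. The vector $\mu_0$ is auxiliary: $0$ is not a label.

For a subspace $H\subseteq K$, let $\Lambda(H)=\{a\in[s]:\mu_a\in H\}$. Call $H$ *anchored* if $\Lambda(H)\neq\emptyset$. Define
$$d(H,H')=\dim H+\dim H'-2\dim(H\cap H').$$

The next lemma uses a random order and a random threshold, in the spirit of [3].

**Lemma 3.** There is a random map $\rho$ from anchored subspaces to $[s]$ that always satisfies $\rho(\langle\mu_a\rangle)=a$ for $a\in[s]$, and has the following properties for all anchored $H,H'$.

**(a)** We have
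$$\Pr[\rho(H)\ne\rho(H')]\le \tfrac12 d(H,H')-\tfrac1{18}\,\mathbf 1[\text{exactly one of }H,H'\text{ contains }\mu_0].$$

**(b)** If $H\cap H'\ne0$, then $\Pr[\rho(H)=\rho(H')]>0$.

*Proof.* The *type* of $H$ is $(\dim H,|\Lambda(H)|)$. A proper subspace $H$ contains at most $\dim H$ of the vectors $\mu_0,\dots,\mu_s$. So the following table defines a threshold $\theta(H)$ for every anchored $H$.

| type of $H$ | $\theta(H)$ |
|---|---|
| $(1,1)$ or $(2,2)$ | $1$ |
| $(2,1)$ or $(3,3)$ | $3/4$ |
| $(3,2)$ | $2/3$ |
| $(3,1)$, or dimension $4$ | $1/3$ |
| dimension $5$ | $0$ |

Choose, independently and uniformly, a linear order on $[s]$, a number $\xi\in[0,1)$ and a label $z\in[s]$. If $\xi<\theta(H)$, let $\rho(H)$ be the first label of $\Lambda(H)$. Otherwise let $\rho(H)=z$. Then $\rho(\langle\mu_a\rangle)=a$.

(a) First suppose that $H\subset H'$ and $\dim H'=\dim H+1$. Put $c=|\Lambda(H)|$ and $c'=|\Lambda(H')|$. The table gives $\theta(H)\ge\theta(H')$. The two labels agree if $\xi\ge\theta(H)$. They also agree if $\xi<\theta(H')$ and the first label of $\Lambda(H')$ lies in $\Lambda(H)$. Hence
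$$\Pr[\rho(H)\ne\rho(H')]\le\theta(H)-\theta(H')\,c/c'.$$
If $\theta(H)\le1/3$, this is at most $1/3$. In the remaining cases the right side takes these values.

| type of $H$ | $c'=1$ | $c'=2$ | $c'=3$ | $c'=4$ |
|---|---|---|---|---|
| $(1,1)$ | $1/4$ | $1/2$ | | |
| $(2,1)$ | $5/12$ | $5/12$ | $1/2$ | |
| $(2,2)$ | | $1/3$ | $1/2$ | |
| $(3,2)$ | | $1/3$ | $4/9$ | $1/2$ |
| $(3,3)$ | | | $5/12$ | $1/2$ |

The bound is always at most $1/2$. It exceeds $4/9=1/2-1/18$ only when $H'$ is proper and $c'=\dim H'$. In that case neither subspace contains $\mu_0$. This proves (a) for such pairs.

In general, go up from $H$ to $H+H'$ and then down to $H'$, one dimension at a time. This takes $d(H,H')$ steps, all through anchored subspaces. If exactly one of $H,H'$ contains $\mu_0$, then membership of $\mu_0$ changes in some step. A union bound gives (a).

(b) Suppose that one threshold, say $\theta(H)$, is less than $1$. With positive probability, $\xi\ge\theta(H)$ and $z$ is the first label of $\Lambda(H')$. Then both subspaces receive $z$.

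Otherwise each subspace is spanned by at most two label vectors. Any four of these vectors are independent, so $H\cap H'\ne0$ forces a common label. With positive probability that label comes first in the order. ∎

## 3. An inequality satisfied by optimal cuts

Put $w_v=\deg v$ for $v\notin T$ and $w_v=2\deg v$ for $v\in T$. Then $\sum_v w_v=2|E|+k$.

**Lemma 4.** Let $e$ be an inner edge that is cut by every optimal extension of $\tau$. Let $\ell$ be an optimal extension and put $X=X(\ell)$. For each vertex $v$, let $H_v\subseteq K$ be a subspace containing $\mu_{\ell(v)}$. For each edge $f=uv$, put $H_f=H_u\cap H_v$. Then
$$28\sum_{f\in E}\bigl(\dim H_f-\mathbf 1[f\notin X]\bigr)+\dim H_e+|\{f\in X:\mu_0\in H_f\}|\ \le\ 14\sum_{v\in V}w_v(\dim H_v-1).\tag{1}$$

*Proof.* Define the integer
$$\Delta=\sum_v w_v(\dim H_v-1)-2\sum_f\bigl(\dim H_f-\mathbf 1[f\notin X]\bigr).$$
It suffices to prove that $|\{f\in X:\mu_0\in H_f\}|\le9\Delta$ and $\dim H_e\le5\Delta$. Distributing the terms $\deg v\,(\dim H_v-1)$ over the edges gives
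$$\Delta=\sum_{uv\in E}d(H_u,H_v)+\sum_{t\in T}\deg t\,(\dim H_t-1)-2|X|.\tag{2}$$

For any labelling $\lambda:V\to[s]$, put
$$\operatorname{cost}(\lambda)=|X(\lambda)|+\sum_{t\in T:\ \lambda(t)\ne\tau(t)}\deg t.$$
Resetting the terminal labels to $\tau$ gives an extension of $\tau$ that cuts at most $\operatorname{cost}(\lambda)$ edges. It does not change the labels at the ends of the inner edge $e$. Therefore
$$\operatorname{cost}(\lambda)\ge|X|,\quad\text{with strict inequality if }e\notin X(\lambda).\tag{3}$$

Let $S=\{v:\mu_0\in H_v\}$ and $\beta=|\partial S|+\sum_{t\in S\cap T}\deg t$. Consider the random labelling $\lambda(v)=\rho(H_v)$. Apply Lemma 3(a) to $(H_u,H_v)$ for each edge $uv$, and to $(\langle\mu_{\tau(t)}\rangle,H_t)$ for each terminal $t$. By (2) and (3),
$$|X|\le\mathbb E\operatorname{cost}(\lambda)\le|X|+\frac\Delta2-\frac\beta{18}.\tag{4}$$
Thus $0\le\beta\le9\Delta$.

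If $H_e\ne0$, then by Lemma 3(b), $\lambda$ leaves $e$ uncut with positive probability. The first inequality of (4) is then strict, so $\Delta\ge1$. Hence $\dim H_e\le5\Delta$ in all cases.

Finally, let $x=|\{f\in X:\mu_0\in H_f\}|$. This is the number of edges of $X$ with both ends in $S$. Change $\ell$ by giving every vertex of $S$ the label $1$. The result has cost at most $|X|-x+\beta$. By (3), $x\le\beta\le9\Delta$. ∎

## 4. Explicit matrices for Hall's condition

The next lemma turns a Hall condition on subspaces into injectivity of a block matrix. The condition is the one that characterizes full noncommutative rank [7]. The proof adapts the Wronskian method of Guruswami and Kopparty [8], which was applied to matching in [4, 10] and to kernelization in [9]. We claim no novelty for this method, but prove the form that we need.

For $n\ge1$, put
$$L=30n^2,\qquad N=(L-5n)^2,\qquad N'=L^2.$$
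Let $P$ be the $N$-dimensional space of univariate polynomials of degree less than $N$.

**Lemma 5.** Let $I=[n]$ and let $J$ be a finite set. In time polynomial in $n+|J|$, one can construct linear maps $A_{ji}:P\to\mathbb Q^{N'}$, for $j\in J$ and $i\in I$, with the following property.

Let $B_i$ and $C_j$ be any spaces of dimension at most $5$. Let $\varphi_{ji}:B_i\to C_j$ be any linear maps such that
$$\sum_i\dim B_i'\le\sum_j\dim\Bigl(\sum_i\varphi_{ji}(B'_i)\Bigr)\quad\text{for all subspaces }B_i'\subseteq B_i.\tag{5}$$
Then the following map is injective:
$$\bigoplus_i P\otimes B_i\to\bigoplus_j\mathbb Q^{N'}\otimes C_j,\qquad (q_i)_i\mapsto\Bigl(\sum_i(A_{ji}\otimes\varphi_{ji})q_i\Bigr)_j.$$

*Proof.* Number the pairs $(j,x)\in J\times[L]$ by distinct integers $z_{j,x}\in[\,|J|L\,]$. Define
$$A_{ji}(g)=\bigl(x^i\,g^{(r)}(z_{j,x})\bigr)_{x\in[L],\ 0\le r<L},$$
where $g^{(r)}$ is the $r$th derivative. In the monomial basis, these matrices have integer entries of polynomial bit length.

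Suppose that $(q_i)$ is a nonzero element of the kernel. View $q_i$ as a polynomial with values in $B_i$. Let $U_i\subseteq P$ be the span of all coordinate polynomials of $q_1,\dots,q_i$, with $U_0=0$. Put $U=U_n$ and $u=\dim U$. Then $1\le u\le5n$.

*Applying (5).* Choose disjoint sets $\mathcal B_1,\dots,\mathcal B_n$ such that $\mathcal B_1\cup\dots\cup\mathcal B_i$ is a basis of $U_i$ for each $i$. Let $\mathcal B$ be their union, and write
$$q_i=\sum_{g\in\mathcal B}g\otimes b_{i,g}.$$
Then $b_{i,g}=0$ whenever $g\in\mathcal B_h$ with $h>i$. The coordinates of $q_i$ span $U_i/U_{i-1}$, so the vectors $b_{i,g}$ with $g\in\mathcal B_i$ are independent. Let $B_i'$ be their span, so that $\sum_i\dim B_i'=u$. Put $r_j=\dim\sum_i\varphi_{ji}(B_i')$. By (5), $\sum_jr_j\ge u$.

*Finding polynomials with zeros of high order.* For $j\in J$ and $x\in[L]$, consider
$$R_{j,x}=\sum_i x^i(1\otimes\varphi_{ji})q_i=\sum_{g\in\mathcal B}g\otimes c_{j,g}(x),\qquad c_{j,g}(x)=\sum_i x^i\varphi_{ji}(b_{i,g}).$$
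Its coordinate polynomials lie in $U$. The kernel equations say that they all vanish to order at least $L$ at $z_{j,x}$.

Regard $x$ as a variable. For $g\in\mathcal B_i$, the vector $x^{-i}c_{j,g}(x)$ is a polynomial in $x$ whose value at $0$ is $\varphi_{ji}(b_{i,g})$. These values span a space of dimension $r_j$. Hence the matrix with columns $c_{j,g}(x)$ has an $r_j\times r_j$ minor that is a nonzero polynomial in $x$. Its degree is at most $r_jn\le5n$.

So for at least $L-5n$ values $x\in[L]$, the coordinates of $R_{j,x}$ span a space of dimension at least $r_j$. For each such $x$, the space $U$ contains $r_j$ independent polynomials that vanish to order at least $L$ at $z_{j,x}$.

*Counting zeros.* For a basis $g_1,\dots,g_u$ of $U$, the Wronskian $\det(g_a^{(b-1)})_{a,b\in[u]}$ is a nonzero polynomial, since the characteristic is zero. Its degree is less than $uN$. A change of basis multiplies it by a nonzero constant.

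At each point $z_{j,x}$ found above, use a basis that includes the $r_j$ vanishing polynomials. Every entry in their rows vanishes to order at least $L-u+1\ge L-5n$. So the Wronskian vanishes there to order at least $r_j(L-5n)$. Its number of zeros, counted with multiplicity, is therefore at least
$$(L-5n)^2\sum_jr_j\ge Nu.$$
This contradicts the degree bound. ∎

## 5. Selecting essential edges

Fix $(G,T)$ with $k\ge1$. The following construction does not depend on any labelling.

### The common space

Let
$$I=E\times\{0,1,\dots,28\},\qquad J=\{(v,r):v\in V,\ 1\le r\le14w_v\}.$$
Call $(f,0)$ the *probe index* of the edge $f$, and call the other 28 indices of $f$ its *relation indices*. Write $i\sim j$ if the edge of $i$ is incident with the vertex of $j$. Identify $I$ with $[n]$, where $n=29|E|$. Since $k\le2|E|$,
$$|J|=28|E|+14k\le2n.$$

Take the maps $A_{ji}$ from Lemma 5. Let $Y=\bigoplus_{j\in J}\mathbb Q^{N'}=\bigoplus_vY_v$, where $Y_v$ collects the summands belonging to $v$. Let $\alpha_i:P\to Y$ have $j$th component $A_{ji}$ if $i\sim j$, and zero otherwise. Define
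$$W=Y\Big/\sum_{i\text{ a relation index}}\alpha_i(P).$$
Let $W_v$ be the image of $Y_v$ in $W$. Let $\pi_f:P\to W$ be $\alpha_{(f,0)}$ followed by the quotient map. For $f=uv$,
$$\pi_f(P)\subseteq W_u+W_v.\tag{6}$$

**Lemma 6.** $\dim W\le15kN$.

*Proof.* Apply Lemma 5 with $B_i=\mathbb Q$ for relation indices, $B_i=0$ for probe indices, and $C_j=\mathbb Q$. Let $\varphi_{ji}$ be the identity if $i$ is a relation index with $i\sim j$, and zero otherwise.

An edge set $E'$ has $28|E'|$ relation indices. The degrees of the vertices incident with $E'$ sum to at least $2|E'|$, so these vertices have at least $28|E'|$ indices in $J$. Thus (5) holds. The subspace factored out of $Y$ therefore has dimension $28|E|N$, and
$$\dim W=14kN+|J|(N'-N).$$
Finally, $|J|(N'-N)\le2n\cdot10nL=600n^4\le(25n^2)^2\le N$. ∎

### Selectable edges

For a space $U$, let $\mathcal F(U)$ be the space of homogeneous polynomial functions of degree five on $U$. It has dimension $\binom{\dim U+4}{5}$.

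Call an edge $e$ *selectable* if, for every $F_0\in\mathcal F(P)$, there is $F\in\mathcal F(W)$ with
$$F\circ\pi_e=F_0\qquad\text{and}\qquad F\circ\pi_f=0\quad\text{for all }f\ne e.$$

**Lemma 7.** At most $(15k)^5$ edges are selectable, and they can be listed in deterministic polynomial time.

*Proof.* Consider the linear map
$$\mathcal F(W)\to\bigoplus_{f\in E}\mathcal F(P),\qquad F\mapsto(F\circ\pi_f)_f.$$
An edge is selectable exactly when the image contains its whole summand. By Lemma 6, the number of such edges is at most
$$\frac{\dim\mathcal F(W)}{\dim\mathcal F(P)}=\prod_{r=0}^4\frac{\dim W+r}{N+r}\le(15k)^5.$$

Exact Gaussian elimination gives coordinates on $W$ and the matrices of the maps $\pi_f$. Since $N=O(|E|^4)$ and the degree is five, the displayed map has a matrix of polynomial size, with rational entries of polynomial bit length. Testing whether its image contains a given summand is a rank computation. ∎

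**Lemma 8.** Every essential inner edge is selectable.

*Proof.* Let $e$ be such an edge, and take $\tau$, $\ell$ and $X$ as in Lemma 4. Define
$$Z=\sum_{v\in V}W_v\otimes\langle\mu_{\ell(v)}\rangle+\sum_{f\in X\setminus\{e\}}\pi_f(P)\otimes\langle\mu_0\rangle\ \subseteq\ W\otimes K.$$
The first two steps prove that
$$\pi_e\otimes1\ \text{ induces an injective map }\ P\otimes K\to(W\otimes K)/Z.\tag{7}$$

*Step 1: Hall's condition.* For $j=(v,r)$, put $C_j=K/\langle\mu_{\ell(v)}\rangle$. Define $B_i$ as follows.

| index $i$ | $B_i$ |
|---|---|
| relation index of $f\notin X$, whose ends have label $a$ | $K/\langle\mu_a\rangle$ |
| relation index of $f\in X$ | $K$ |
| probe index of $e$ | $K$ |
| probe index of $f\in X\setminus\{e\}$ | $\langle\mu_0\rangle$ |
| probe index of $f\notin X$ | $0$ |

For $i\sim j$, let $\varphi_{ji}$ be induced by the identity of $K$. This is well defined in the first row because the vertex of $j$ has label $a$. For all other pairs, let $\varphi_{ji}=0$.

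Take subspaces $B_i'\subseteq B_i$. For indices in the first row, let $D_i\subseteq K$ be the preimage of $B_i'$. For the other indices, let $D_i=B_i'$. Define $H_v$ as the span of $\mu_{\ell(v)}$ and all $D_i$ whose edge is incident with $v$. The right side of (5) is then exactly $14\sum_vw_v(\dim H_v-1)$.

If $i$ belongs to $f=uv$, then $D_i\subseteq H_u\cap H_v=H_f$. Hence $\dim B_i'$ is at most

- $\dim H_f-\mathbf 1[f\notin X]$ for each of the 28 relation indices of $f$;
- $\dim H_e$ for the probe index of $e$;
- $\mathbf 1[f\in X,\ \mu_0\in H_f]$ for the probe index of $f\ne e$.

So (5) follows from (1), and the map in Lemma 5 is injective.

*Step 2: proof of (7).* Suppose that $(\pi_e\otimes1)q\in Z$. Lift this relation to $Y\otimes K$. We obtain elements $q_i\in P\otimes K$ such that
$$\sum_i(\alpha_i\otimes1)q_i\in\bigoplus_vY_v\otimes\langle\mu_{\ell(v)}\rangle.$$
Here $q_{(e,0)}=q$, while $q_{(f,0)}\in P\otimes\langle\mu_0\rangle$ for $f\in X\setminus\{e\}$, and $q_{(f,0)}=0$ for $f\notin X$.

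Let $\bar q_i$ be the image of $q_i$ in $P\otimes B_i$. Reduce each component $j=(v,r)$ of the relation modulo $\mu_{\ell(v)}$. This gives $\sum_i(A_{ji}\otimes\varphi_{ji})\bar q_i=0$ for every $j$. By Step 1, all $\bar q_i$ vanish. Since $B_{(e,0)}=K$, we get $q=0$.

*Step 3: the determinant.* Let $\lambda_1,\dots,\lambda_5$ be any linear forms on $P$, and let $\varepsilon_1,\dots,\varepsilon_5$ be the standard basis of $K$. By (7), there is a linear map $\Phi:W\otimes K\to K$ that vanishes on $Z$ and satisfies
$$\Phi(\pi_e(g)\otimes\varepsilon_r)=\lambda_r(g)\,\varepsilon_r\qquad(g\in P,\ r\in[5]).$$
For $y\in W$, let $M(y)$ be the $5\times5$ matrix of the map $x\mapsto\Phi(y\otimes x)$. Its entries are linear in $y$. Hence $F(y)=\det M(y)$ defines an element of $\mathcal F(W)$.

We evaluate $F$ at $y=\pi_f(g)$.

- If $f\notin X$, both ends of $f$ have the same label $a$. By (6), $y\otimes\mu_a\in Z$. Thus $M(y)\mu_a=0$ and $F(y)=0$.
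- If $f\in X\setminus\{e\}$, then $y\otimes\mu_0\in Z$. Thus $M(y)\mu_0=0$ and $F(y)=0$.
- If $f=e$, then $M(y)$ is diagonal and $F(y)=\lambda_1(g)\cdots\lambda_5(g)$.

Products of five linear forms span $\mathcal F(P)$, so $e$ is selectable. ∎

### Proof of Theorem 1

If $k=0$, contract all edges. Otherwise list the selectable edges by Lemma 7. If some inner edge $e$ is not selectable, contract it, delete loops, and start again on the new graph.

By Lemma 8, $e$ is not essential. So every $\tau$ has an optimal extension that gives both ends of $e$ the same label. Labellings with this property correspond to labellings of $G/e$, with the same cut edges. The contraction therefore preserves every value $\operatorname{opt}(\tau)$. Since $e$ is inner, it also preserves the terminals and their degrees.

After at most $|E|$ rounds, every inner edge is selectable. There are then at most $(15k)^5$ inner edges and at most $k$ other edges. Finally, discard isolated non-terminals. ∎

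## 6. Kernels

### Proof of Theorem 2

We first bound the capacity, using the isolation argument of Dahlhaus et al. [5].

For a terminal $t$, use a maximum flow to find a set $S$ with $S\cap T=\{t\}$ that minimizes $|\partial S|$. Let $A$ be the label class of $t$ in an optimal labelling. Submodularity and the choice of $S$ give
$$|\partial(A\cup S)|\le|\partial A|+|\partial S|-|\partial(A\cap S)|\le|\partial A|.$$
Give all of $S$ the label of $t$. The new cut consists of $\partial(A\cup S)$ and the old cut edges with both ends outside $A\cup S$. It is therefore no larger than the old cut. So merging $S$ into $t$ preserves the optimum.

Do this for each terminal in turn. After the step for $t$, we have $\deg t\le|\partial A|$ for every set $A$ with $A\cap T=\{t\}$. Later steps preserve this property, because they leave $\deg t$ unchanged and only restrict the available sets $A$. Summing over the classes of an optimal labelling gives $k\le2\operatorname{opt}$.

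If $k>2p$, output a fixed no-instance. Otherwise apply Theorem 1 and delete isolated vertices. The result is an equivalent instance with the same budget and at most $(30p)^5+2p$ edges. If a simple graph is required, subdivide every edge once, which does not change the optimum. ∎

### Two further consequences

Edge Multicut asks whether $r$ given vertex pairs can all be separated by deleting at most $p$ edges. The previous kernel size was $r^{O(1)}p^{O(\log p)}$ [6].

**Corollary 9.** Edge Multicut has a deterministic kernel with $O(r^5(p+1)^5)$ edges.

*Proof.* For each vertex $t$ that occurs in a pair, add a new terminal $t'$ joined to $t$ by $p+1$ parallel edges. Replace $t$ by $t'$ in all pairs. Deleting $p$ edges cannot separate $t$ from $t'$, so the answer is unchanged. The capacity is at most $2r(p+1)$.

The minimum multicut size is the minimum of $\operatorname{opt}(\tau)$ over all $\tau$ that give the two members of each pair different labels. Theorem 1 preserves this value. ∎

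In Group Feedback Edge Set, each edge has an orientation $(u,v)$ and a label $g$ from a finite group $\Gamma$. The task is to delete at most $p$ edges so that every remaining cycle has product $1$, where backward edges contribute inverses. Equivalently, we seek $\phi:V\to\Gamma$ violating at most $p$ of the equations $\phi(v)=\phi(u)g$. We assume that group operations take polynomial time. For unrestricted $\Gamma$, the previous bounds were quasipolynomial in $p$ [6, 14].

**Corollary 10.** For $p\ge2$, an instance of Group Feedback Edge Set can be reduced in polynomial time to an equivalent instance over the same group with $O((p\log p)^5)$ edges. The bound does not depend on $\Gamma$.

*Proof.* We use a theorem of Lee and Wahlström [12, Theorem 3]. In a vertex-weighted group-labelled graph, it gives a polynomial-time $O(\log\mathrm{OPT})$-approximation for the minimum weight of a vertex set meeting all cycles whose product is not $1$.

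To apply it to edges, subdivide every edge, keeping its label on one half and putting $1$ on the other. Give the new vertices weight $1$, and give each old vertex its degree as weight. An old vertex in a solution can then be replaced by its incident edges at no extra cost. So we either conclude that the answer is no, or find a feedback edge set $D$ of size $O(p\log p)$ in the original graph.

Find $\phi$ satisfying all equations outside $D$. Replace the label $g$ of each edge $(u,v)$ by $\phi(u)g\phi(v)^{-1}$. This change of variables preserves the optimum, and all edges outside $D$ now have label $1$.

Replace each $(u,v)\in D$ by a path $u,u',v',v$. Its middle edge carries the label of $(u,v)$, and its other two edges have label $1$. This also preserves the optimum.

Let $G_0$ be the graph without the middle edges, and let its terminals be the $2|D|$ new vertices. Its capacity is $2|D|$. For any assignment of group elements to the terminals, the least number of violated equations in $G_0$ is the multiway cut value of the induced partition. We may therefore replace $G_0$ by the network from Theorem 1, with all labels $1$, and restore the middle edges. ∎

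## 7. Uncut constraints allow exponential selection

For a red/blue colouring $\tau$ of $T$, let $\operatorname{cu}_G(\tau)$ be the Two-Sets Cut-Uncut optimum. This is the least number of bichromatic edges in an extension of $\tau$ in which the terminals of each colour lie in one connected component of that colour.

We add an addressing scheme to the binary-tree selector of [2]. This shows that Theorem 1 has no analogue for these values.

**Proposition 11.** For infinitely many $k$, there is a network of capacity $k$ such that every network with the same terminals and the same values $\operatorname{cu}$ has $2^{\Omega(\sqrt k)}$ edges.

*Proof.* Fix $h\ge2$ and a table $\sigma:\{0,1\}^h\to\{0,1\}$. Build a graph as follows.

- Join a terminal $t_0$ to a vertex $z$ by $2h^2$ parallel edges.
- For each $x\in\{0,1\}^h$, join a vertex $v_x$ to $z$ by $h^2+\sigma(x)$ parallel edges.
- For each $i\in[h]$ and $b\in\{0,1\}$, add a complete binary tree of depth $h-1$. Its root is a new terminal $t_{i,b}$, and its leaves are the vertices $v_x$ with $x_i=b$. The trees share only leaves.

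The capacity is $k=2h^2+4h$. Let $\tau_x$ colour the $h$ terminals $t_{i,x_i}$ blue and all other terminals red. We claim that
$$\operatorname{cu}(\tau_x)=h^2+h(h-1)+\sigma(x).$$
This number is less than $2h^2$.

For the upper bound, colour blue exactly the $h$ tree paths from the blue roots to $v_x$. Both colour classes are connected, and the cut has the stated size.

For the lower bound, consider any solution of size less than $2h^2$. Then $z$ is red and at most one leaf is blue. Each blue root must reach the other blue roots, so it has a blue tree path to a leaf of its own tree. The unique blue leaf thus lies in all $h$ of these trees, and must be $v_x$. Each of the $h(h-1)$ subtrees hanging off these paths has a red leaf. So each contains a cut edge, counting its attaching edge. The edges between $v_x$ and $z$ are also cut. This proves the claim.

The values $\operatorname{cu}$ therefore determine all $2^h$ bits of $\sigma$. A network on these terminals with $m$ edges can be described by $O(m\log(m+h))$ bits, ignoring isolated non-terminals. Hence some $\sigma$ requires $m=\Omega(2^h/h)=2^{\Omega(\sqrt k)}$. ∎
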